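\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\eop}{\hspace*{\fill}{\footnotesize $\blacksquare$}\medskip}
\newcommand{\pf}{{\em Proof}.\quad}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\hW}{\mathcal{W}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\oA}{\overline{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The classification of finite skew translation quadrangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

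\subsection*{Abstract}
Skew translation generalized quadrangles (STGQs) are the source of almost all known finite generalized quadrangles. Those of order $(t,t)$ have been determined. We classify the finite STGQs of all orders, with no assumption on the elation group. In particular,
\begin{itemize}
\item[--] we determine the generic STGQs, that is, those without Property (*): they are Hermitian quadrangles in characteristic $2$ or dual Suzuki--Tits quadrangles;
\item[--] we prove the Centrality conjecture and the ``Zero, one or all'' conjecture of K. Thas;
\item[--] we show that every elation generalized quadrangle of order $(t^2,t)$ is an STGQ, so that these quadrangles are classified as well.
\end{itemize}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a group of order $s^2t$, with $s,t>1$, and let $\bS$ be a normal subgroup of order $t$. Suppose that $G$ has $t+1$ subgroups $A_i$ of order $s$ such that
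\begin{equation}\label{kantor}
A_iA_j\cap A_k=A_i\bS\cap A_j=1\qquad\mbox{for distinct } i,j,k.
\end{equation}
The cosets of the groups $A_i$ and $A_i^*=A_i\bS$ then define a generalized quadrangle (GQ) $\mS$ of order $(s,t)$, on which $G$ acts as an elation group about a point $x$. The pair $(\mS^x,G)$ is a {\em skew translation generalized quadrangle} (STGQ). Apart from $\hH(4,q^2)$ and its dual, all known finite GQs are obtained from STGQs by duality and Payne derivation.

K. Thas \cite{Central} started a program to classify STGQs, built around two properties. An STGQ is {\em central} if $\bS\leq Z(G)$; this is a local Moufang condition, and the {\em Centrality conjecture} says that it always holds. An STGQ has {\em Property (*)} if $G/\bS$ is abelian, and it is {\em generic} otherwise. The generic case is the main obstacle, since there is then no a priori bound on the nilpotency class of $G$, and no bilinear form to work with. In this paper we complete the program.

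\subsection{The known results}

We will use the following four theorems. Here $\hH_n(q)$ is the Heisenberg group of order $q^{2n+1}$ over $\F_q$, and ``EGQ'' and ``TGQ'' stand for elation and translation GQ.

\begin{theorem}[Chen, see \cite{LEGQ}; Hachenberger \cite{Hach}]\label{pgroup}
The elation group of a finite STGQ is a $p$-group.
\end{theorem}

\begin{theorem}[Square STGQs]\label{square}
Let $(\mS^x,G)$ be an STGQ of order $(q,q)$.
\begin{itemize}
\item[(i)] {\rm (\cite{Central}; \cite{Ghi,BGS})} If $q$ is odd, then $\mS\cong\hW(q)$, and $G$ acts as the classical elation group $\hH_1(q)$.
\item[(ii)] {\rm (Ott \cite{Ott}, Feng \cite{Feng})} If $q$ is even, then $G$ is abelian, so that $\mS$ is a TGQ.
\end{itemize}
\end{theorem}

\begin{theorem}[K. Thas \cite{Isom}]\label{heis}
An EGQ of order $(q^2,q)$ with elation group $\hH_2(q)$ is a flock quadrangle.
\end{theorem}

\begin{theorem}[K. Thas \cite{Central}]\label{two}
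A finite STGQ with two distinct elation groups at its elation point is isomorphic to $\hH(3,q^2)$, with $q$ even.
\end{theorem}

It is also shown in \cite{Central} that nonsquare STGQs with (*) are central, that EGQs of order $(t^2,t)$ satisfying a geometric form of (*) are STGQs, and that generic STGQs have ideal subquadrangles under additional hypotheses on their Frattini subgroup. EGQs of order $(s,t)$ with $t$ a prime were treated by Bamberg, Penttila and Schneider \cite{BPS}.

\subsection{Main results}

All quadrangles are finite and thick.

\begin{maintheorem}[Classification]\label{MT1}
Let $(\mS^x,G)$ be an STGQ of order $(s,t)$. Then $t=q$ is a prime power, and one of the following holds.
\begin{itemize}
\item[(i)] $s=q$, and $\mS$ is $\hW(q)$ with $q$ odd, or a TGQ with $q$ even.
\item[(ii)] $s=q^2$, and $\mS$ is a flock quadrangle.
\item[(iii)] $s=q^2$, $q$ is odd, and $\mS$ is the dual of a TGQ $\mathbf{T}(\mO)$ with $\mO$ a good egg.
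\item[(iv)] $s=q^2$, $q=2^h$ with $h\geq3$ odd, and $\mS$ is the dual of $\mathbf{T}_3(\mO)$ with $\mO$ the Suzuki--Tits ovoid.
\end{itemize}
\end{maintheorem}

All these quadrangles are STGQs \cite[\S\S3--4]{Central}. In (iii), $\mathbf{T}(\mO)$ is the translation dual of the dual of a flock quadrangle \cite{III}. So the known constructions yield all STGQs. (We do not classify their input, namely flocks and pseudo-ovals.)

\begin{maintheorem}[Centrality and generic STGQs]\label{MT2}
Every STGQ is central. A generic STGQ has characteristic $2$, and is isomorphic to $\hH(3,q^2)$ or to a dual Suzuki--Tits quadrangle; exactly one of its groups $A_i^*$ is normal.
\end{maintheorem}

The last statement proves the ``Zero, one or all'' conjecture of \cite{Central} on the number of normal groups $A_i^*$, and shows that ``zero'' does not occur.

\begin{maintheorem}[EGQs of order $(t^2,t)$]\label{MT3}
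Every EGQ of order $(t^2,t)$ is an STGQ. Hence it is one of the quadrangles {\rm (ii)--(iv)} above.
\end{maintheorem}

\subsection{Structure of the paper}

In Part I we count fixed lines in an eigenspace, which gives the first assertion of Main Theorem \ref{MT3}, and centrality when $s=t^2$. We then prove the Core Lemma, which produces central elements of $G/\bS$ inside the images of the $A_i$, whatever the class of $G$.

Part II treats the order $(q^2,q)$. For odd $q$ these central elements lead to a triad with too many centers, unless (*) holds. For even $q$ we reduce the problem to a functional equation over $\F_q$, and solve it.

In Part III we use the Core Lemma again to exclude all other orders.

\section{Some preliminaries}

We refer to \cite{PT} for generalized quadrangles. We write $[a,b]=a^{-1}b^{-1}ab$ and $H^\times=H\setminus\{1\}$, and $\Tr$ is the absolute trace.

\subsection{Kantor families}

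Let $(\mS^x,G)$ be an EGQ of order $(s,t)$, with Kantor family $(\{A_i\},\{A_i^*\})$. The {\em affine points} are the elements of $G$, and the {\em affine lines} are the cosets $gA_i$. The lines through $x$ are denoted by $[A_i]$, and the points of $[A_i]$ other than $x$ form the set $\Omega_i=G/A_i^*$. The following facts are standard.
\begin{itemize}
\item[(E1)] For each $i$, $G$ is the disjoint union of $A_i^*$ and the sets $A_j^\times A_i$, $j\neq i$. In particular the $A_j$ generate $G$.
\item[(E2)] The stabilizer of an affine line meeting $[A_i]$ is sharply transitive on $\Omega_j$ for $j\ne i$.
\item[(E3)] If $s=t^2$, every triad of lines has exactly $t+1$ centers \cite[1.2.4]{PT}.
\end{itemize}

\subsection{STGQs}

An EGQ is an STGQ when $G$ contains a group $\bS$ of $t$ symmetries with center $x$. Then $s\geq t$. We put $T=G/\bS$, denote images in $T$ by a bar, and let $\Phi$ be the Frattini subgroup of $T$. For $i\neq j$ we have $T=\oA_i\oA_j$, and an element of $G\setminus\bS$ has fixed points in at most one $\Omega_i$. We often use the following remark.
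\begin{itemize}
\item[(P)] A group of order $n^2>1$ has at most $n+1$ subgroups of order $n$ which pairwise meet trivially. If it has $n+1$, they cover the group, which is then elementary abelian, and the endomorphisms preserving each of them form a field of order at most $n$ \cite{Andre}.
\end{itemize}
The dual Suzuki--Tits quadrangles are generic STGQs, and are not flock quadrangles \cite[\S4]{Central}.

\subsection{Finite fields}

\begin{theorem}\label{fields}
\begin{itemize}
\item[(i)] {\rm (Carlitz \cite{Carlitz})} For $q$ odd, a permutation of $\F_q$ which fixes $0$ and $1$ and preserves the quadratic character of differences is a field automorphism.
\item[(ii)] {\rm (Blokhuis \cite{Blok})} For $q$ odd, a $q$-subset of $\F_{q^2}$ which contains $0$ and $1$, and in which all differences are squares, is $\F_q$.
\item[(iii)] {\rm (Payne \cite{Payne})} Let $q=2^h$. If $F:\F_q\to\F_q$ is additive and $b\mapsto F(b)/b$ permutes $\F_q^\times$, then $F(b)=cb^{2^k}$ with $\gcd(k,h)=1$.
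\end{itemize}
\end{theorem}

\bigskip
\begin{center}{\bf PART I\\ STRUCTURE THEORY}\end{center}

\section{Fixed lines, and EGQs of order $(t^2,t)$}

\begin{lemma}[Fixed Line Lemma]\label{fixed}
Let $g$ be an automorphism of a GQ of order $(t^2,t)$. For a fixed line $L$, let $\tau_L(g)$ be the number of other fixed lines meeting $L$, minus the number of fixed points on $L$. Then $\tau_L(g)$ does not depend on $L$.
\end{lemma}

\pf
Let $U$ be the space of real functions on the lines whose sum over the lines through any point is $0$. It is an eigenspace of the concurrency graph, of dimension
\[
\frac{t^2(st+1)}{s+t}=1+(s+1)(t-1),
\]
cf. \cite[1.2.2]{PT}. Project each line $M$ orthogonally into $U$, and rescale to get a unit vector $u_M$. For $M\neq M'$, the product $\la u_M,u_{M'}\ra$ only depends on whether the lines meet. The vectors of the lines through a point add up to $0$, so it is $-1/t$ if they meet, and $1/t^2$ otherwise.

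For $M\ne L$ meeting $L$, put $w_M=u_M+u_L/t$. These vectors are orthogonal to $u_L$, and $w_M\perp w_{M'}$ if $M$ and $M'$ meet $L$ in different points. The $t$ vectors belonging to one point $y$ of $L$ form a regular simplex, spanning a space $U_y$ of dimension $t-1$. Comparing dimensions, $U=\mathbb{R}u_L\oplus\bigoplus_yU_y$. Hence the trace of $g$ on $U$ is $1+\tau_L(g)$.
\eop

\begin{theorem}\label{egq}
An EGQ $(\mS^x,G)$ of order $(t^2,t)$ is a central STGQ.
\end{theorem}

\pf
Let $f_i(g)$ be the number of affine lines meeting $[A_i]$ which are fixed by $g\in G$, and $\alpha_i(g)$ the number of fixed points in $\Omega_i$. By Lemma \ref{fixed}, $\chi=f_i-\alpha_i$ is independent of $i$.

Let $N$ be the set of $g\in G^\times$ with $\alpha_i(g)>0$ for all $i$. Then $\chi$ vanishes on $G^\times\setminus N$, since $\alpha_i(g)=0$ implies $f_i(g)=0$. For $g\in N$ all $f_i(g)$ vanish by (E2), so $\alpha_i(g)=-\chi(g)=:\alpha(g)$ for all $i$. By (E2) and the orbit counting lemma, $\sum_g(f_0-\alpha_0)(g)=0=\sum_g(f_0-\alpha_0)(g)\alpha_1(g)$. This reads
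\[
\sum_{g\in N}\alpha(g)=s(t-1),\qquad \sum_{g\in N}\alpha(g)^2=s^2(t-1).
\]
As $0<\alpha(g)\leq s$, we get $\alpha(g)=s$ on $N$, and $|N|=t-1$. So $\bS=N\cup\{1\}$ is a group of $t$ symmetries.

Let $a\in A_i^\times$ and $j\neq i$. Then $\tau_{[A_j]}(a)=t-1$ by (E2). The only fixed point of $a$ on the affine line $A_i$ is $A_i^*$, so by Lemma \ref{fixed} all lines through this point are fixed. Thus $azA_i=zA_i$ for $z\in\bS$, and $[a,z]\in A_i\cap\bS=1$. By (E1), $\bS\leq Z(G)$.
\eop

\section{Characters and cores}

{\em From now on, $(\mS^x,G)$ is an STGQ of order $(s,t)$ with $s>t$.} So $G$ is a $p$-group, and $m=s/t>1$ is a power of $p$. We put
\[
\widehat G=G/[\bS,G],\qquad \widehat\bS=\bS/[\bS,G],\qquad \hat t=|\widehat\bS|>1,
\]
and identify $A_i$ with its image in $\widehat G$. In the central case the hats can be ignored.

\subsection{Characters}

The divisibility argument in the next proof is a form of Benson's congruence \cite[1.9.1]{PT}; compare \cite[\S2]{Feng}.

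\begin{lemma}\label{char}
Let $\lambda\neq1$ be a linear character of $\widehat\bS$. There is a unique irreducible complex $G$-module $V_\lambda$ on which $\bS$ acts through $\lambda$. For each $i$ it is induced from the character $az\mapsto\lambda(z)$ of $A_i\bS$. It has dimension $s$, and its character vanishes outside $\bS$. Moreover, $m+1$ divides $t+1$.
\end{lemma}

\pf
Let $\chi_i$ be the induced character. Let $V$ be an irreducible module over $\lambda$, with character $\psi$, and let $e_i=s^{-1}\sum_{a\in A_i}a$, acting on $V$. The rank $n_i$ of $e_i$ is the multiplicity of $\psi$ in $\chi_i$. The sum of the elements of $\bS$ annihilates $V$, so (E1) gives
\begin{equation}\label{frame}
\sum_{j\neq i}e_je_i=\frac1m\,e_i .
\end{equation}
Hence $D=\sum_je_j$ satisfies $D^2=(1+1/m)D$. Taking the trace of $D$, we see that $m+1$ divides $\sum_in_i$.

This holds for every $V$, so the values of $\sum_i\chi_i$ are divisible by $m+1$ as algebraic integers. At an element outside $\bS$ at most one $\chi_i$ is nonzero, so each $\chi_i$ is divisible by $m+1$ there. Therefore
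\[
|G|\,n_i=\sum_g\chi_i(g)\overline{\psi(g)}\equiv st\,\psi(1)\pmod{m+1}.
\]
The right side is a power of $p$, so $n_i\neq0$ for all $i$ and all $V$. By Mackey's formula $\la\chi_i,\chi_j\ra=1$ for $i\neq j$. So there is only one $V$, and $\chi_i=\psi$ for all $i$. The remaining claims follow, as $\sum_in_i=t+1$.
\eop

For $z\in Z(T)$, taking commutators of preimages in $\widehat G$ defines a homomorphism $[z,\cdot]:T\to\widehat\bS$.

\begin{corollary}\label{cor}
\begin{itemize}
\item[(i)] If $\bS\leq C\leq G$ and some $\lambda\neq1$ extends to a linear character of $C$, then $[G:C]\geq s$. In particular $\bS\leq[G,G]$.
\item[(ii)] For $z\in Z(T)^\times$ the map $[z,\cdot]$ is onto. The groups $Z(T)$ and $\widehat\bS$ are elementary abelian, so $[z,\Phi]=1$.
\item[(iii)] If $\oA_i\cap Z(T)\neq1$, then $[\Phi:\Phi\cap\oA_i]\leq s/\hat t$.
\item[(iv)] In $\widehat G$, let $g\notin A_i^*$. Define $\ell_g:A_i\cap gA_i^*g^{-1}\to\widehat\bS$ by $g^{-1}ag\in A_i\ell_g(a)$. Then $\ell_g$ is a surjective homomorphism with kernel $A_i\cap gA_ig^{-1}$.
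\end{itemize}
\end{corollary}

\pf
(i) The module induced from the extension is a multiple of $V_\lambda$.

(ii) If some $\lambda\neq1$ were trivial on $[z,T]$, a preimage of $z$ would act as a scalar on $V_\lambda$, although it has trace $0$. For $\lambda$ of order $p$, the homomorphism $z\mapsto\lambda\circ[z,\cdot]$ is therefore injective. So $Z(T)$ has exponent $p$, and then so has $\widehat\bS=[z,T]$.

(iii) For $1\ne z\in\oA_i\cap Z(T)$, the kernel of $[z,\cdot]$ has index $\hat t$ and contains $\oA_i\Phi$.

(iv) By Mackey's irreducibility criterion, $\lambda\circ\ell_g\neq1$ for every $\lambda\neq1$.
\eop

\subsection{The Core Lemma}

Put $Y=\Phi\cap Z(T)$ and $Y_i=Y\cap\oA_i$.

\begin{lemma}[Core Lemma]\label{core}
Suppose that $\hat t^{\,2}\geq s$. If $A_i$ is not elementary abelian, then $Y_i\neq1$.
\end{lemma}

\pf
We work in $\widehat G$ and write $A=A_i$. We first claim that, for $a\in Z(A)$ and $a'=gag^{-1}$,
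\begin{equation}\label{dagger}
a'\notin A^*\quad\Longrightarrow\quad \Phi(A)\leq C_A(a')=A\cap gA^*g^{-1}.
\end{equation}
Indeed, $a'$ is central in $gA^*g^{-1}$, so
\[
A\cap gA^*g^{-1}\ \leq\ C_A(a')\ \leq\ A\cap a'Aa'^{-1}=\ker\ell_{a'} .
\]
By Corollary \ref{cor}(iv), the first group has order at least $\hat t$, and the last one has order at most $s/\hat t\leq\hat t$. So the three groups coincide, and $\ell_{a'}$ is defined on all of $A$. Its image is elementary abelian, and (\ref{dagger}) follows.

Now choose $1\neq a\in Z(A)\cap\Phi(A)$. Then $a$ commutes with its conjugates inside $A^*$, and by (\ref{dagger}) with all others. So the normal closure $N$ of $a$ is abelian. Note that $\overline N\leq\Phi$.

Let $H\leq\overline N$ be a normal subgroup of $T$ which is minimal subject to $H\cap\oA\neq1$. Let $H_1$ be a normal subgroup of $T$ of index $p$ in $H$. Then $H_1\cap\oA=1$, so $H\cap\oA=\la\bar b\ra$ has order $p$, with $b\in Z(A)$. All conjugates of $\bar b$ lie in $\bar bH_1$, and this coset meets $\oA$ only in $\bar b$.

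Let $g\in\widehat G$. Since $b$ lies in the abelian normal subgroup $N\widehat\bS$, it commutes with $gbg^{-1}$. By (\ref{dagger}), either $gbg^{-1}\in A^*$ or $g^{-1}bg\in A^*$. In both cases $\bar g$ centralizes $\bar b$. So $\bar b\in Y_i$.
\eop

\section{Coordinates under (*)}\label{coord}

In this section $\bS$ is central and $T$ is abelian. Both are elementary abelian by Corollary \ref{cor}(ii), and we write them additively. Name three of the indices $\infty,0,1$, and identify $A_0$ and $A_\infty$ with one group $E$ in such a way that $\oA_1$ is the diagonal. Then $G=E\times E\times\bS$, with
\[
(v,w,c)(v',w',c')=(v+v',\,w+w',\,c+c'+B(v',w))
\]
for a bi-additive map $B$, and
\[
A_\infty=\{(0,w,0)\},\qquad A_j=\{(v,M_jv,f_j(v))\}\quad(j\neq\infty).
\]
Here $M_0=0$, $f_0=0$, $M_1=1$, and $M_j-M_k$ is invertible for $j\neq k$. Since $A_j$ is a group,
\[
f_j(v+v')=f_j(v)+f_j(v')+B(v',M_jv).
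\]
So $B$ is symmetric and each $M_j$ is self-adjoint. For odd $p$ we get $f_j(v)=\frac12B(M_jv,v)+L_j(v)$ with $L_j$ additive. By (\ref{kantor}), $j\mapsto f_j(v)$ is a bijection onto $\bS$ for each $v\neq0$.

We now let $\lambda$ run over $\mathrm{Hom}(\bS,\F_p)$. For $\lambda\ne0$ the form $\lambda B$ is nondegenerate, by Corollary \ref{cor}(ii). Fix $\lambda_0\neq0$, and define self-adjoint maps $C_\lambda$ by $\lambda B(v,w)=\lambda_0B(C_\lambda v,w)$. Let $\mC$ and $\mM$ be the $\F_p$-algebras generated by the $C_\lambda$ and by the $M_j$.

\begin{lemma}\label{commute}
The algebras $\mC$ and $\mM$ centralize each other. For either of them, each nonzero submodule or quotient module of $E$ has at least $t$ elements.
\end{lemma}

\pf
We have $\lambda_0B(C_\lambda M_jv,w)=\lambda B(v,M_jw)=\lambda_0B(M_jC_\lambda v,w)$. Each algebra contains $t$ maps with invertible differences.
\eop

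Recall that if a field $F$ acts on $E$ by self-adjoint maps, then each $\lambda B$ is the trace of a unique $F$-bilinear form.

\bigskip
\begin{center}{\bf PART II\\ STGQS OF ORDER $(q^2,q)$}\end{center}

\medskip
In this part $(s,t)=(q^2,q)$. By Theorem \ref{egq} the STGQ is central, so $\hat t=q$ and the Core Lemma applies.

\section{Odd characteristic}

\subsection{There are no generic STGQs}

Let $z\in Z(T)$ and $i\neq j$. Write $z=\bar b\bar a$ with $a\in A_i$ and $b\in A_j$. Then $\bar a$ and $\bar b$ commute, and we put $\kappa_{ij}(z)=[a,b]\in\bS$.

\begin{lemma}[Triad Lemma]\label{triad}
Let $q$ be odd and $z\in Z(T)\setminus\oA_i$. Then the $q$ elements $\kappa_{ij}(z)$, $j\neq i$, are distinct.
\end{lemma}

\pf
Let $g$ be a preimage of $z$, and let $\kappa\in\bS$. Since $z$ has odd order, the lines $A_i$, $gA_i$ and $g^{-1}\kappa^{-1}A_i$ meet $[A_i]$ in three different points, so they form a triad. Its centers other than $[A_i]$ have the form $aA_j$, with $a\in A_i$ and $j\neq i$.

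Write $g=b_ja_jc_j$ with $b_j\in A_j$, $a_j\in A_i$ and $c_j\in\bS$. Then
\[
a^{-1}ga=b_ja_j\,c_j[g,a],\qquad a^{-1}g^{-1}a=b_j^{-1}a_j^{-1}\,\kappa_{ij}(z)\,(c_j[g,a])^{-1}.
\]
The line $aA_j$ meets a line $g'A_i$ precisely when $a^{-1}g'a\in A_jA_i$. So it is a center if and only if $[g,a]=c_j^{-1}$ and $\kappa_{ij}(z)=\kappa$. By Corollary \ref{cor}(iv), the first equation has $q$ solutions $a$ for each $j$. By (E3), exactly one $j$ satisfies the second.
\eop

\begin{theorem}\label{oddstar}
If $q$ is odd, then $T$ is elementary abelian.
\end{theorem}

\pf
Suppose not, so that $Y\neq1$. Let $z\in Y^\times$. If $A_i$ and $A_j$ are abelian and $z=\bar b\bar a$ as above, then $\bar a$ centralizes $\oA_i$ and $\oA_j$. So $\bar a\in Z(T)$, and $\kappa_{ij}(z)=[\bar a,z]=1$ by Corollary \ref{cor}(ii). By the Triad Lemma, at most two of the $A_i$ are abelian. In particular $q$ is not a prime, so $q\geq9$.

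By the Core Lemma, $Y_i\neq1$ for at least $q-1$ indices. Fix one of them, $i$. Then $|Y/Y_i|\leq q$ by Corollary \ref{cor}(iii), and at least $q-2$ nontrivial groups $Y_j$ embed in $Y/Y_i$. As $(q-2)(p-1)>q-1$, two of their images meet nontrivially. So there are distinct $j,k\neq i$ and an element $z\in Y_k^\times\cap Y_jY_i$. Then $\kappa_{ij}(z)=1$ by Corollary \ref{cor}(ii), and $\kappa_{ik}(z)=1$ because $z\in\oA_k$. This contradicts the Triad Lemma.
\eop

\subsection{Identification}

\begin{theorem}\label{odd}
If $q$ is odd, then $\mS$ is a flock quadrangle, or the dual of $\mathbf{T}(\mO)$ for a good egg $\mO$.
\end{theorem}

\pf
We use \S\ref{coord}. The Triad Lemma, for $i=\infty$ and $z=(v,0)$, shows that $j\mapsto B(M_jv,v)$ is injective for $v\neq0$. In particular $B(v,v)\neq0$. Let $\zeta$ be a primitive $p$-th root of unity. Counting the zeros of $B(v,v)$ gives
\[
q=q^2+\sum_{\lambda\neq0}\sum_{v}\zeta^{\lambda B(v,v)}.
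\]
Each inner sum is $\pm q$, the sign being determined by the discriminant of $\lambda B$. So all signs are negative, and all $\det C_\lambda$ are squares in $\F_p$.

We claim that $\mC$ or $\mM$ is a field of order $q$. Suppose first that $E$ is a simple $\mC$-module. By Lemma \ref{commute} and Schur's lemma, $\mM$ is a field of order $q$ or $q^2$. In the second case the $C_\lambda$ lie in $\mM$ and are squares there, so they form $\F_q$ by Theorem \ref{fields}(ii).

Suppose next that $U$ is a proper nonzero $\mC$-submodule. Its orthogonal space $U^\perp$ for $\lambda_0B$ is a submodule with $B(U,U^\perp)=0$. So $E=U\oplus U^\perp$, and both summands are simple of order $q$. Following $M_j$ by the projection onto $U$ gives $q$ endomorphisms of the $\mC$-module $U$, which are distinct as the $B(M_jv,v)$ are. Hence $\mathrm{End}_\mC(U)=\F_q$, and $C_\lambda$ acts on $U$ as a scalar $c_\lambda\in\F_q$. Likewise it acts on $U^\perp$ as a scalar $c'_\lambda$. The additive permutation $c_\lambda\mapsto c'_\lambda$ fixes $1$, and preserves the quadratic character because $\det C_\lambda$ is a square. It is multiplicative by Theorem \ref{fields}(i), so $\mC\cong\F_q$. This proves the claim.

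If $\mC=\F_q$, identify $\bS$ with $\F_q$ by $\lambda(c)=\Tr(C_\lambda c)$. Then $B$ is $\F_q$-bilinear and nondegenerate, so $G\cong\hH_2(q)$, and Theorem \ref{heis} applies.

Finally let $\mM=\F_q$, and index so that $M_j=j$. For a $1$-dimensional $\F_q$-subspace $U$ of $E$, the Kantor family induces an STGQ of order $(q,q)$ in the group $U\times U\times\bS$. It is the classical one by Theorem \ref{square}(i), so this group has an automorphism which centralizes $\bS$ and inverts each member of the induced family. That automorphism must be $(v,w,c)\mapsto(-v,-w,c)$. So $f_j(-v)=f_j(v)$, and $L_j=0$.

The automorphisms $\theta_j:(v,w,c)\mapsto(v,w+jv,c+\frac12B(jv,v))$ of $G$ now permute the Kantor family. The collineations $(0,w,c)\theta_j$ form an abelian group $\F_q\oplus E\oplus\bS$, which fixes $[A_\infty]$ pointwise and is sharply transitive on the lines not meeting $[A_\infty]$. So the dual of $\mS$ is a TGQ $\mathbf{T}(\mO)$. The egg $\mO$ consists of the stabilizers of the points of the line $A_0$, namely $\bS$ and
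\[
\pi_v=\{(j,-jv,\tfrac12B(jv,v)) \mid j\in\F_q\},\qquad v\in E.
\]
The span of $\bS,\pi_v,\pi_{v'}$ contains $\pi_{v''}$ precisely when $v''$ is on the affine $\F_q$-line through $v$ and $v'$. So it contains exactly $q+1$ elements of $\mO$, which means that $\mO$ is good at $\bS$.
\eop

\section{Even characteristic}\label{even}

In this section $q=2^h$.

\subsection{A central factor}

\begin{lemma}\label{factor}
There is a subgroup $Z\leq Z(T)$ of order $q^2$ such that each $Z_i=Z\cap\oA_i$ has order $q$. Its preimage $\widetilde Z$ in $G$ is elementary abelian, and so is $X=T/Z$.
\end{lemma}

\pf
Suppose first that $T$ is not abelian. Let $g\in A_i$ be an involution and $y$ an affine point. Then $g$ fixes a point collinear with $y$: there is one on the line joining $y$ and $gy$ if these are collinear, and one in $\{y,gy\}^\perp$ otherwise, as both sets have odd size. By (E2) this point is on $[A_i]$. So $g$ fixes $\Omega_i$ pointwise, and all conjugates of $\bar g$ lie in $\oA_i$.

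Let $z=\bar b\bar a\in Z(T)$, with $a\in A_i$ and $b\in A_j$. The factors commute and $z^2=1$, so $a^2=b^2=1$. Conjugating $z=\bar b\bar a$ therefore gives another factorization in $\oA_j\oA_i$, so $\bar a$ and $\bar b$ are central. Thus $Z=Z(T)$ equals $Z_iZ_j$ for all $i\neq j$. By (P), both $Z$ and $T/Z$ have order at least $q^2$, and so $|Z_i|=q$.

Suppose next that $T$ is abelian, and use \S\ref{coord}. As $A_j$ has exponent $2$, we have $B(v,M_jv)=0$. Comparing orders, the kernel of $B(v,\cdot)$ is $\{M_jv\}_j$ for $v\neq0$.

If $E$ were a simple $\mC$-module, $\mM$ would be a field of order $q^2$ or $q$. In the first case $\lambda_0B(v,v)=\Tr(bv^2)$ with $b\neq0$, which is not identically zero. In the second case the $\lambda B$ are traces of alternating forms on $\F_q^2$; these are proportional, so $\mC\subseteq\mM$ and $E$ is not simple.

So $E$ has a simple $\mC$-submodule $U$ of order $q$. If $\lambda_0B$ were nondegenerate on $U$, then $B(v,\cdot):U\to\bS$ would be bijective for $0\ne v\in U$, whereas $B(v,v)=0$. So $B(U,U)=0$, and $U=\{M_jv\}_j$ for each such $v$. Now take $Z=U\times U$.

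In both cases the $Z_i$ cover $Z$, so $\widetilde Z$ has exponent $2$. The claim on $X$ follows from (P).
\eop

\subsection{The standard form}

Commutation gives a pairing $\omega:Z\times X\to\bS$. By Corollary \ref{cor}(ii), $\lambda\omega$ is nondegenerate for each nonzero $\lambda\in\mathrm{Hom}(\bS,\F_2)$, and $Z_i$ is the annihilator of the image $X_i$ of $A_i$ in $X$. So the $q$ maps $C_\lambda$ of $Z$ defined by $\lambda\omega(z,u)=\lambda_0\omega(C_\lambda z,u)$ preserve all $Z_i$, and form a field $\F_q$ by (P). Identifying $\bS$ with $\F_q$ by $\lambda(c)=\Tr(C_\lambda c)$ makes $\omega$ linear in $z$. We may therefore assume that
\[
X=Z=\F_q^2,\qquad \omega=\la\cdot,\cdot\ra,\qquad \la(a,d),(a',d')\ra=ad'+da',
\]
and that the groups $X_i=Z_i$ are the $1$-dimensional subspaces. Any symplectic basis may be used. Put $Q(a,d)=ad$.

\begin{lemma}[Standard form]\label{standard}
There are an additive map $\rho:\F_q^2\to\F_q$ and a bi-additive map $\gamma$ such that $G=X\times Z\times\bS$, with
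\begin{multline*}
(u,z,c)(u',z',c')=\\
\big(u+u',\ z+z'+\rho(u)u',\ c+c'+\la z,u'\ra+\rho(u)Q(u')+\gamma(u,u')\big).
\end{multline*}
Any complement of $\bS$ in $\widetilde Z$ can serve as $\{(0,z,0)\}$, and the coordinates of $T$ can be changed by $(u,z)\mapsto(u,z+Nu)$ for any additive $N$. These changes affect $\gamma$ but not $\rho$.
\end{lemma}

\pf
Squaring in $T$ maps $X_i$ into $Z_i$, so it has the form $u\mapsto\rho(u)u$, where we put $\rho(0)=0$. The commutator of $u$ and $v$ in $T$ is then $\rho(u+v)(u+v)+\rho(u)u+\rho(v)v$. In $G$ we have $[g^2,g']=[[g,g'],g]$, because $\widetilde Z$ has exponent $2$. This says that
\[
\rho(u)\la u,v\ra=(\rho(u+v)+\rho(v))\la u,v\ra .
\]
So $\rho$ is additive on independent pairs, and hence additive.

The displayed product defines a group $G_\gamma$ for every $\gamma$. A central extension of $X$ by $Z$ is determined by its squaring map, so we may identify $T$ with $G_0/\bS$, and any identification respecting $X$ and $Z$ will do.

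Now $G$ and $G_0$ are central extensions of $T$ by $\bS$. Both split over $Z$, and they have the same commutator pairing on $Z\times T$. In their Baer difference, the two chosen splittings thus give a central subgroup which maps isomorphically onto $Z$. So the difference is inflated from $X$. Finally, every class in $H^2(X,\bS)$ contains a bi-additive cocycle $\gamma$.
\eop

Define functions $o$ and $\varphi$ on $\F_q^2$ as follows. For $z\in Z_i$, let $(0,z,o(z))\in A_i$. For $(u,z,c)\in A_i$, let $\varphi(u)=\la z,u\ra$; this is well defined since $u$ determines $z$ modulo $Z_i$. On each subspace $\F_qe$, the function $o$ is additive, and $\varphi(ae)$ is $a$ times an additive function of $a$. Squaring an element of $A_i$ gives the basic equation
\begin{equation}\label{basic}
o(\rho(u)u)+\rho(u)Q(u)+\varphi(u)=\gamma(u,u).
\end{equation}
By Lemma \ref{standard} we may add any additive function to $o$, and any function $\la Nu,u\ra$ to $\varphi$. We also note that, for $\alpha\in\F_q$, the following map is an automorphism of $G$:
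\[
\theta_\alpha:(u,z,c)\mapsto(u,\ z+\alpha u,\ c+\alpha Q(u)).
\]

The only GQ of order $(4,2)$ is the flock quadrangle $\hH(3,4)$ \cite[5.3.2]{PT}. {\em We assume $q\geq4$ for the rest of this section.}

\subsection{Homogeneous components}

A function on $\F_q^2$ is uniquely a sum of homogeneous functions, with degrees taken modulo $q-1$. We say that degree $2^i+2^j$ has {\em type} $\{i,j\}$, where $i,j$ are taken modulo $h$ and may be equal. Different types give different degrees.

Call a function {\em quadratic} if it is the diagonal of a bi-additive map. Its components are quadratic again. The one of type $\{i,j\}$ is a bilinear form in $u^{2^i}$ and $u^{2^j}$ if $i\neq j$, and the $2^i$-th power of a quadratic form if $i=j$.

Write $\rho=\sum_j\rho_j$, where $\rho_j$ is the $2^j$-th power of a linear form. We need two remarks.
\begin{itemize}
\item[(H1)] Let $j\neq0$, and let $\ell\neq0$ be a linear form. Then $\ell^{2^j}Q$ has type $\{j,1\}$ and is not quadratic, since its monomials are reduced and their exponents have total binary weight $3$.
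\item[(H2)] The function $\varphi$ only has components of types $\{0,j\}$. So if it is quadratic, it has the form $\la Nu,u\ra$, and we may assume $\varphi=0$.
\end{itemize}
In particular, suppose that $o(\rho(u)u)=\rho(u)Q(u)$ for all $u$. By (\ref{basic}) and (H2) we may assume $\varphi=0$. Then $\gamma$ is alternating, hence a coboundary, and we may assume $\gamma=0$ too.

\begin{proposition}\label{evenstar}
If $T$ is abelian, then $\mS$ is a flock quadrangle.
\end{proposition}

\pf
Here $\rho=0$, so we may take $\gamma=0$. Then $G\cong\hH_2(q)$, and Theorem \ref{heis} applies.
\eop

\begin{lemma}\label{oval}
We may assume that $o$ is homogeneous of degree $2^k$, with $\gcd(k,h)=1$. If $e_1+e_2+e_3=0$ with $e_1,e_2$ independent, then
\begin{equation}\label{arc}
o(e_1)+o(e_2)+o(e_3)\neq0.
\end{equation}
\end{lemma}

\pf
Let $A_1,A_2,A_3$ correspond to $e_1,e_2,e_3$, and let $a\in\F_q^\times$. There are $g_n\in A_n$ lying over $ae_n\in X$ with $g_1g_2g_3\in\bS$. Multiplying each $g_n$ by $(0,be_n,o(be_n))$ changes this product by
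\[
F(b)+ab\la e_2,e_3\ra,\qquad\mbox{where } F(b)=\textstyle\sum_no(be_n).
\]
By (\ref{kantor}) the product is never trivial. So this additive function of $b$ is not surjective, and has a nonzero root. As $a$ is arbitrary, $F(b)/b$ permutes $\F_q^\times$, and $F$ is a monomial by Theorem \ref{fields}(iii).

Write $o=\sum_ko_k$ with $o_k$ of degree $2^k$. Call a triple of $1$-dimensional subspaces {\em $k$-flat} if $o_k$ agrees on their union with the $2^k$-th power of a linear form. We have shown that each triple fails to be $k$-flat for exactly one $k$. Among four subspaces, if two triples are $k$-flat then all four are. So if one triple is not $k$-flat, at least three are not, and the four triples have the same exceptional $k$. Hence $k$ is the same for all triples. The other components of $o$ are additive, and can be removed.
\eop

From now on $T$ is not abelian, so $\rho\neq0$. The first term of (\ref{basic}) is $\sum_j\rho_j^{2^k}o$, and its $j$-th summand has type $\{j+k,k\}$.

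\subsection{The Hermitian case}

The proof below reverses the twisting construction described in \cite{Central}.

\begin{proposition}\label{herm}
If $k=1$, then $\rho(a,d)=\beta^{-1}\Tr(\beta a)$ for a suitable basis and some $\beta\neq0$, and $\mS\cong\hH(3,q^2)$.
\end{proposition}

\pf
By (\ref{basic}), $\rho_{j-1}^2o+\rho_jQ$ is quadratic for $1\leq j<h$. If $\rho_0=0$, then all $\rho_j$ vanish by (H1). So we may choose the basis such that $\rho_0(a,d)=a$. For $j=1$ we get
\[
a^2o(a,d)+(\beta a^2+\beta'd^2)ad=b_1a^4+b_2a^2d^2+b_3d^4 .
\]
Putting $a=0$ gives $b_3=0$. After adding the square of a linear form to $o$, we have $o(1,\tau)=\beta\tau+\beta'\tau^3$.

We apply (\ref{arc}) three times. The vectors $\tau'(1,\tau)$, $\tau(1,\tau')$ and $(\tau+\tau',0)$ give $\beta+\beta'\tau\tau'\neq0$ for all distinct nonzero $\tau,\tau'$. So $\beta\beta'=0$. If $\beta=0$, then $o(v^2,v)=\beta'v$ is additive in $v$, against (\ref{arc}). So $\beta\neq0=\beta'$. Finally, the vectors $(1,0)$, $(1,\tau)$ and $(0,\tau)$ give $\beta+o(0,1)\tau\neq0$ for all $\tau\neq0$, so $o(0,1)=0$. Thus $o=\beta Q$.

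Now (H1) gives $\rho_j=\beta\rho_{j-1}^2$ for $1\leq j<h$, so $\epsilon=\beta\rho$ equals $\Tr(\beta a)$. We regard $\epsilon$ as a homomorphism $G\to\F_2$.

The involution $\theta=\theta_{1/\beta}$ multiplies $(u,z,c)$ by $(0,u/\beta,o(u/\beta))$. So it preserves $\epsilon$ and every $A_i$, and it induces a collineation fixing $x$ linewise. Hence $\{g\theta^{\epsilon(g)} \mid g\in G\}$ is a second elation group at $x$. Its quotient by $\bS$ is abelian, because $\theta^{\epsilon(g)}$ cancels the term $\rho(u)u'$. So $\mS$ is a flock quadrangle by Proposition \ref{evenstar}, and it is $\hH(3,q^2)$ by Theorem \ref{two}.
\eop

\subsection{The Suzuki--Tits case}

\begin{proposition}\label{tits}
If $k\neq1$, then $h$ is odd, $\rho(a,d)=a^{2^k}$ for a suitable basis, and $\mS$ is the dual Suzuki--Tits quadrangle.
\end{proposition}

\pf
Take $1<k<h$, and put $\sigma=2^k$.

{\em Step 1: the map $\rho$.} For $j\neq0,k$, the only term of type $\{j,1\}$ on the left of (\ref{basic}) is $\rho_jQ$. So $\rho_j=0$ by (H1).

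The only term of type $\{k,k\}$ is $\rho_0^\sigma o$, which is therefore the $\sigma$-th power of a quadratic form. If $\rho_0\neq0$, this form is divisible by $\rho_0$. Then $o$ agrees with an additive function outside $\ker\rho_0$, against (\ref{arc}).

So $\rho=\rho_k$, and we may take $\rho(a,d)=a^\sigma$. By (H1), $\rho^\sigma o$ must have the type of $\rho Q$, that is, $\{2k,k\}=\{k,1\}$. So $h=2k-1$, and $a^{\sigma^2}=a^2$.

{\em Step 2: the map $o$.} We now have
\[
a^2o(a,d)+a^{\sigma+1}d=b_1a^{\sigma+2}+b_2a^2d^\sigma+b_3a^\sigma d^2+b_4d^{\sigma+2},
\]
and $a=0$ gives $b_4=0$. After adding the $\sigma$-th power of a linear form to $o$, we may assume $o(0,1)=0$ and $o(1,\tau)=\tau+b_2\tau^\sigma+b_3\tau^2$.

Apply (\ref{arc}) to the first and last triples of vectors used in the previous proof. It shows that $o(1,\tau)^{1/\sigma}/\tau$ permutes $\F_q^\times$. By Theorem \ref{fields}(iii), $b_2=b_3=0$. So $o(a,d)=a^{\sigma-1}d$, and $o(\rho(u)u)=\rho(u)Q(u)$.

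We may thus assume $\varphi=0$ and $\gamma=0$. With $e_\tau=(1,\tau)$ and $e_\infty=(0,1)$, the multiplication rule gives
\begin{align*}
A_\tau&=\{(ae_\tau,\ be_\tau,\ \tau(a^{\sigma+2}+b^\sigma)+L_\tau(a)) \mid a,b\in\F_q\},\\
A_\infty&=\{(ae_\infty,\ be_\infty,\ L_\infty(a)) \mid a,b\in\F_q\},
\end{align*}
with additive maps $L_\tau$ and $L_\infty$. Adding an additive function of $u$ to the last coordinate, we make $L_0=L_\infty=0$.

{\em Step 3: the maps $L_\tau$.} Let $\delta=\tau+\tau'\neq0$ and $L=(L_\tau+L_{\tau'})/\delta$. The condition $A_\infty A_\tau\cap A_{\tau'}=1$ implies
\[
a^{\sigma+2}+ab+b^\sigma\neq L(a)\qquad\mbox{for } a\neq0.
\]
For $b=a^{\sigma+1}y$ the left side is $a^{\sigma+2}(1+y+y^\sigma)$, and $1+y+y^\sigma$ runs over the elements of trace $1$. So $\Tr(L(a)/a^{\sigma+2})=0$. Writing $L(a)=\sum_{i=1}^hc_ia^{2^i}$ and replacing $a$ by $1/a$, we get
\[
\sum_i\Tr(c_ia^{n_i})=0\quad\mbox{for all } a\ne0,\qquad n_i=2^k+2-2^i .
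\]
Consider the cyclic binary words of the $n_i$ modulo $q-1$.
\begin{itemize}
\item For $i=1$ and $i=k$ there is a single one.
\item For $1<i<k$ the ones are in positions $1$ and $i,\dots,k-1$. There is a unique longest run of zeros, of length $k$.
\item For $k<i\leq h$ the ones are in positions $k$ and $i,\dots,h$. There is a unique longest run of zeros, of length $k-1$.
\end{itemize}
Within each of the last two cases the number of ones determines $i$. So for $i\neq1,k$, the cyclotomic coset of $n_i$ has size $h$ and contains no other $n_{i'}$. Hence $c_i=0$ for these $i$, and $c_k=c_1^\sigma$. That is,
\[
L_\tau(a)+L_{\tau'}(a)=(\tau+\tau')(\alpha a^2+\alpha^\sigma a^\sigma),\qquad\alpha=\alpha(\tau,\tau').
\]
For distinct $\tau_1,\tau_2,\tau_3$, adding the three relations gives, in the obvious notation,
\[
\delta_{12}\xi=\delta_{23}\xi',\quad \delta_{12}\xi^\sigma=\delta_{23}\xi'^\sigma,\qquad
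\mbox{with } \xi=\alpha_{12}+\alpha_{13},\ \ \xi'=\alpha_{23}+\alpha_{13}.
\]
If $\xi\neq0$, then $\xi^{\sigma-1}=\xi'^{\sigma-1}$. So $\xi=\xi'$ and $\delta_{12}=\delta_{23}$, which is false. Hence $\alpha$ is constant, and applying $\theta_\alpha$ to the Kantor family makes all $L_\tau$ zero.

So for given $q$ at most one quadrangle arises with $k\neq1$. The dual Suzuki--Tits quadrangle is not a flock quadrangle, so by Propositions \ref{evenstar} and \ref{herm} it is this one.
\eop

\bigskip
\begin{center}{\bf PART III\\ COMPLETION OF THE CLASSIFICATION}\end{center}

\section{The remaining orders}

\begin{proposition}\label{orders}
An STGQ with $s>t$ has $s=t^2$.
\end{proposition}

We do not assume centrality here.

\subsection{Even characteristic}

This is a parity argument in the style of Nyberg's bound \cite{Nyberg}. Take $\lambda$ of order $2$. Then $V_\lambda$ is induced from a real linear character, so it is the complexification of a Euclidean $G$-module. Let $v_i$ be a real unit vector fixed by $A_i$. By Lemma \ref{char}, $\la v_i,v_j\ra^2=\mathrm{tr}(e_ie_j)=1/s$ for $i\neq j$. By (\ref{frame}),
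\[
\sum_{j\neq0,1}\la v_0,v_j\ra\la v_j,v_1\ra=(t/s-1)\la v_0,v_1\ra .
\]
The left side is a sum of $t-1$ terms $\pm1/s$. So $s-t=t(m-1)$ is an odd multiple of $\sqrt s$, and $t=\sqrt s$.

\subsection{Odd characteristic: reduction to (*)}

Let $p$ be odd, and suppose that $s\neq t^2$. Since $m+1$ divides $t+1$, the number $t$ is an odd power of $m$. So $t\geq m^3$, $s\geq m^4$, and $s$ is a square.

The first lemma adapts a commutator argument familiar from Camina groups \cite{Mac}.

\begin{lemma}\label{big}
If $\bS$ is not central, then $T$ has a maximal subgroup outside which all conjugacy classes have size at least $s/\hat t$.
\end{lemma}

\pf
Choose a normal subgroup of $G$ of index $p$ in $[\bS,G]$, and calculate modulo this subgroup. Then $[\bS,G]$ is central, and we identify it with the group of $p$-th roots of unity. For $g\in G$, the map $\lambda_g:z\mapsto[z,g]$ is a character of $\widehat\bS$. The homomorphism $g\mapsto\lambda_g$ is nontrivial, and its kernel $K$ has index at most $\hat t$. By Corollary \ref{cor}(i), $\bS\leq[G,G]\leq K$. So $\bS$ is central in $K$, and the identification above extends to a linear character $\nu$ of $\bS$.

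Let $g\notin K$, and let $C=\{y\in K \mid [y,g]\in\bS\}$. Then $y\mapsto\nu([y,g])$ is a linear character of $C$ which extends $\lambda_g\ne1$. So $s\leq[G:C]\leq\hat t\,|\bar g^T|$ by Corollary \ref{cor}(i). Any maximal subgroup containing $\overline K$ will do.
\eop

\begin{lemma}\label{small}
The set $J=\{i \mid |\oA_i\cap\Phi|\leq m\}$ has more than $t/2+1$ elements. Moreover, $\hat t\geq s/m^2$.
\end{lemma}

\pf
Let $\Lambda=\mathrm{Hom}(T,\F_p)$, and let $\Lambda_i$ be the annihilator of $\oA_i$. The $\Lambda_i$ are nonzero and meet pairwise trivially, and $[\Lambda:\Lambda_i]=s/|\oA_i\cap\Phi|$. For $i\notin J$ this index is at most $t/p$, so $|\Lambda_i|-1\geq(p-1)|\Lambda|/t$. So fewer than $t/2$ indices lie outside $J$.

If $\hat t<s/m^2$, then $\bS$ is not central. By Lemma \ref{big}, all classes outside some maximal subgroup $M$ of $T$ have size at least $pm^2$. More than $t/2$ of the groups $\oA_i$, $i\in J$, are not contained in $M$. A class lies in a coset of $\Phi$, so it meets such a group in at most $m$ elements. No nontrivial class meets two of these groups. Hence
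\[
(1-1/p)s^2=|T\setminus M|>\frac t2\cdot\frac{(1-1/p)s}{m}\cdot pm^2=\frac p2(1-1/p)s^2,
\]
a contradiction.
\eop

\begin{lemma}
The group $T$ is abelian, and $\bS$ is central.
\end{lemma}

\pf
We have $\hat t^{\,2}\geq s^2/m^4\geq s$, so the Core Lemma applies. We claim that more than $t/2+1$ of the $A_j$ are abelian. This is clear unless $A_i$ is nonabelian for some $i\in J$. In that case $Y_i\neq1$, and Corollary \ref{cor}(iii) gives $|\Phi|\leq ms/\hat t\leq m^3\leq t$. So fewer than $t/2$ of the $\oA_j$ meet $\Phi$ nontrivially, and the others are abelian.

As in the proof of Theorem \ref{oddstar}, $Z(T)$ is the product of its intersections with any two abelian groups $\oA_j$. If $Z(T)\neq T$, then (P) shows that $Z(T)$ and $T/Z(T)$ both have order greater than $t^2/4$. So $m>t/4\geq m^3/4$, which is absurd. Thus $T$ is abelian, and $\bS$ is central by Lemma \ref{big}.
\eop

\subsection{Odd characteristic: a lacunary polynomial}

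We can now use \S\ref{coord}. Since $s<t^2$, Lemma \ref{commute} shows that $E$ is simple for both $\mC$ and $\mM$. By Schur's lemma, $\mC=\mM=\F_s$, and we may take $E=\F_s$ and $\lambda_0B(v,w)=\Tr(bvw)$.

The resulting $\F_s$-structure on $T$ is determined by the commutator map, so it does not depend on the indices called $\infty,0,1$. The $\oA_i$ are $t+1<s$ points of the projective line of $T$, and we represent them by a set $\Delta\subseteq\F_s$.

For $\mu\in\F_s$ and a primitive $p$-th root of unity $\zeta$ we have
\[
\sum_{j\ne\infty}\sum_{v}\zeta^{\lambda_0f_j(v)-\frac12\Tr(b\mu v^2)}=t,
\]
since for $v\neq0$ the sum over $j$ vanishes. Let $\eta$ be the quadratic character of $\F_s$. For $M_j\neq\mu$, the inner sum is $\pm\sqrt s\,\eta(M_j-\mu)$ times a power of $\zeta$, with a sign independent of $j$. For $M_j=\mu$ it is $0$ or $s$.

Divide by $\sqrt s$ and reduce modulo $1-\zeta$. As $p$ divides $t/\sqrt s$, we get $\sum_j\eta(M_j-\mu)\equiv0\pmod p$. So the polynomial $\sum_j(M_j-X)^{(s-1)/2}$ vanishes on $\F_s$, and is zero.

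This identity is preserved by affine changes of the coordinate $M_j$, and any $d\in\Delta$ may play the role of $\infty$. By Lucas's theorem on binomial coefficients, we conclude that
\begin{equation}\label{sums}
\sum_{d'\in\Delta\setminus\{d\}}(d'-d)^{-e}=0\qquad(d\in\Delta)
\end{equation}
for $e=1$, and for $e=(R^2-1)/2$ whenever $R$ is a power of $p$ with $p\leq R\leq\sqrt s$.

We finish in the manner of R\'edei \cite{Redei}. Let $g(X)=\prod_{d\in\Delta}(X-d)$. We claim that
\begin{equation}\label{lacunary}
g(X)=g_0(X^R)+Xg_1(X^R)
\end{equation}
for suitable polynomials $g_0,g_1$, whenever $R$ is a power of $p$ with $p\leq R\leq p\sqrt s$.

The case $e=1$ of (\ref{sums}) says that $g''$ vanishes on $\Delta$. So $g''=0$, which is (\ref{lacunary}) for $R=p$. Assume (\ref{lacunary}) for some $R\leq\sqrt s$. For $d\in\Delta$ write $g(d+X)=u(X^R)+Xv(X^R)$, where $u(0)=0\neq v(0)$. Then
\[
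1-\sum_{e\geq1}X^e\sum_{d'\neq d}(d'-d)^{-e}=\frac{Xg'(d+X)}{g(d+X)}=\sum_{n\geq0}\Big(\frac{-u(X^R)}{Xv(X^R)}\Big)^n .
\]
The exponents in the $n$-th term are at least $n(R-1)$, and are congruent to $-n$ modulo $R$. So the exponent $(R^2-1)/2$ only occurs for $n=(R+1)/2$, with coefficient $(-u'(0)/v(0))^n$.

By (\ref{sums}), $0=u'(0)=g_0'(d^R)+dg_1'(d^R)$ for all $d\in\Delta$. Comparing degrees, $g_0'=g_1'=0$. So (\ref{lacunary}) holds for $pR$, and the claim follows.

For $R=p\sqrt s$ we can thus write $g=h_0^R+Xh_1^R$, with $h_0,h_1\in\F_s[X]$ of degree less than $s/R$. Raising $g(d)=0$ to the power $s/R$ shows that the nonzero polynomial $h_0+X^{s/R}h_1$ vanishes on $\Delta$. Its degree is less than $2s/R<\sqrt s<t$. This contradiction proves Proposition \ref{orders}.
\eop

\section{Proof of the main theorems}

Let $(\mS^x,G)$ be an STGQ of order $(s,t)$. If $s=t$, it has (*) by (P), and Theorem \ref{square} shows that it is central and falls under case (i) of Main Theorem \ref{MT1}.

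Otherwise $(s,t)=(q^2,q)$ by Proposition \ref{orders}, and the STGQ is central by Theorem \ref{egq}. For odd $q$ it has (*) by Theorem \ref{oddstar}, and Theorem \ref{odd} identifies it. For $q=2$ it is $\hH(3,4)$. For even $q\geq4$ it is identified by Propositions \ref{evenstar}, \ref{herm} and \ref{tits}, the last two of which cover the generic case. This proves Main Theorem \ref{MT1}, and together with Theorem \ref{egq} also Main Theorem \ref{MT3}.

For Main Theorem \ref{MT2} it remains to count the normal groups $A_i^*$ of a generic STGQ. By Lemma \ref{standard}, commutators in $T$ are given by $\rho(u)v+\rho(v)u$. So $A_i^*$ is normal if and only if $\rho$ vanishes on $X_i$. Now $\rho$ is $\beta^{-1}\Tr(\beta a)$, or $a^\sigma$, or (for $q=2$) a nonzero linear form. Each of these vanishes on exactly one $X_i$.
\eop

\begin{thebibliography}{99}

\bibitem{Andre} J. Andr\'e, \"Uber nicht-Desarguessche Ebenen mit transitiver Translationsgruppe, {\em Math. Z.} {\bf 60} (1954).

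\bibitem{BGS} J. Bamberg, S. P. Glasby and E. Swartz, AS-configurations and skew-translation generalised quadrangles, {\em J. Algebra} {\bf 421} (2015); arXiv:1405.5063.

\bibitem{BPS} J. Bamberg, T. Penttila and C. Schneider, Elation generalised quadrangles of order $(s,p)$, where $p$ is prime, arXiv:0709.0800.

\bibitem{Blok} A. Blokhuis, On subsets of $\mathrm{GF}(q^2)$ with square differences, {\em Indag. Math.} {\bf 46} (1984).

\bibitem{Carlitz} L. Carlitz, A theorem on permutations in a finite field, {\em Proc. Amer. Math. Soc.} {\bf 11} (1960).

\bibitem{Feng} T. Feng, On finite generalized quadrangles of even order, {\em Adv. Math.} (2023); arXiv:2206.11437.

\bibitem{Ghi} D. Ghinelli, Characterization of some $4$-gonal configurations of Ahrens--Szekeres type, {\em European J. Combin.} {\bf 33} (2012).

\bibitem{Hach} D. Hachenberger, Groups admitting a Kantor family and a factorized normal subgroup, {\em Des. Codes Cryptogr.} {\bf 8} (1996).

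\bibitem{Mac} I. D. Macdonald, Some $p$-groups of Frobenius and extra-special type, {\em Israel J. Math.} {\bf 40} (1981).

\bibitem{Nyberg} K. Nyberg, Perfect nonlinear S-boxes, in {\em Advances in Cryptology, EUROCRYPT '91}, Springer, 1991.

\bibitem{Ott} U. Ott, On AS-configurations, skew-translation generalised quadrangles of even order and a conjecture of Payne, {\em J. Algebra} (2021).

\bibitem{Payne} S. E. Payne, A complete determination of translation ovoids in finite Desarguian planes, {\em Atti Accad. Naz. Lincei Rend.} {\bf 51} (1971).

\bibitem{PT} S. E. Payne and J. A. Thas, {\em Finite Generalized Quadrangles}, second edition, European Mathematical Society, 2009.

\bibitem{Redei} L. R\'edei, {\em Lacunary Polynomials over Finite Fields}, North-Holland, 1973.

\bibitem{III} J. A. Thas, Generalized quadrangles of order $(s,s^2)$, III, {\em J. Combin. Theory Ser. A} {\bf 87} (1999).

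\bibitem{LEGQ} K. Thas, {\em A Course on Elation Quadrangles}, European Mathematical Society, 2012.

\bibitem{Isom} K. Thas, Isomorphisms of groups related to flocks, {\em J. Algebraic Combin.} {\bf 36} (2012), 111--121.

\bibitem{Central} K. Thas, Central aspects of skew translation quadrangles, I, {\em J. Algebraic Combin.} {\bf 48} (2018); section numbers refer to arXiv:1406.4002.

\end{thebibliography}

\end{document}
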